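\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\w}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title{Anomalous Sound Damping and Divergent Viscosity\\ in KMS States of Two-Dimensional QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that ordinary viscous hydrodynamics fails for thermal quantum fields in one space dimension. Consider a KMS state with spatially decaying correlations in which the static self-coupling of the sound mode does not vanish. Then the mean width of the sound peak at wave numbers of order $k$ is at least of order $k^{3/2+\varepsilon}$, for every $\varepsilon>0$. Here $3/2$ is the conjectured Kardar--Parisi--Zhang exponent. Moreover, the Green--Kubo integral for the viscosity, taken up to time $t$, is not $O(t^a)$ for any $a<2-\sqrt3$. Nothing is assumed about the dynamics at large times. We verify the hypotheses, without perturbation theory, for the $P(\phi)_2$ model at arbitrary coupling and at all temperatures outside a discrete set.
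\end{abstract}

\tableofcontents

\section{Introduction}

A hot system of interacting quantum fields is expected to behave on large scales like a viscous fluid. A sound wave of small wave number $k$ should decay at a rate proportional to $k^2$. The constant should be given by a Green--Kubo integral, that is, by the time integral of an equilibrium correlation function of the stress tensor. Whether this picture is correct is therefore a question about thermal Wightman functions at large times.

The existence of these functions is by now well understood. Fredenhagen and Lindner \cite{FL} constructed KMS states of massive scalar theories to all orders of renormalized perturbation theory, from the spatial decay of correlations. Among the problems they left for the future are the time asymptotics of such states, non-equilibrium thermodynamics, and an analysis beyond formal power series. In two spacetime dimensions, non-perturbative KMS states are available through the work of H{\o}egh-Krohn \cite{HK} and of G\'erard and J\"akel \cite{GeJ}, see also \cite{JR}.

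Transport has been much harder to reach. In perturbation theory, even the leading approximation to the viscosity requires the summation of infinitely many graphs \cite{Jeon}. The perturbative return to equilibrium which holds for a spatially cutoff interaction is lost in the adiabatic limit \cite{DFP}. Non-perturbative results on timelike clustering, such as \cite{JNW}, do not control transport coefficients.

In one space dimension the fluid picture is in fact believed to be wrong. The velocity of a sound wave depends on its own amplitude, so that thermal fluctuations dephase it faster than any finite viscosity would. Mode coupling and renormalization group arguments \cite{FNS,vB,Spohn} place the sound peak in the Kardar--Parisi--Zhang (KPZ) universality class. They predict a width $k^{3/2}$ and a Green--Kubo integral growing like $t^{1/3}$. For relativistic quantum fields this prediction was worked out by Delacr\'etaz, Fitzpatrick, Katz and Walters \cite{DFKW}.

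Such behavior has been proved for \emph{stochastic} dynamics. For the asymmetric exclusion process, Landim, Quastel, Salmhofer and Yau \cite{LQSY} obtained the lower bound $t^{1/4}$, and the exponent $1/3$ was established later \cite{BS}. Bernardin and Gon\c{c}alves \cite{BG} treated an anharmonic chain with added noise. For Hamiltonian dynamics the closest results are due to Prosen \cite{Prosen} and Doyon \cite{Doyon}. They project the current onto observables quadratic in the conserved densities and obtain finite positive lower bounds on diffusion constants. Doyon also obtains the KPZ exponent as a bound, under clustering assumptions on time-dependent correlations which are taken from the expected phenomenology. We are not aware of an unconditional proof of anomalous transport for a Hamiltonian system which is not integrable.

In this paper we give a proof which makes no use of integrability or of its absence. Let $\Gamma(k)$ be the first absolute moment of the sound peak about the sound frequency, and let $\zeta(t)$ be the Green--Kubo integral up to time $t$. For a local field theory in a spatially clustering KMS state we show, in Theorems \ref{thm:sound} and \ref{thm:GK}, that
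\[
 \frac1\kappa\int_\kappa^{3\kappa}\Gamma(k)\,dk\ \ge\ c_\varepsilon\,\kappa^{3/2+\varepsilon}\quad(\kappa\to0),
 \qquad
 \limsup_{t\to\infty}t^{-a}\zeta(t)=\infty\quad(a<2-\sqrt3),
\]
provided one static three-point function $G$ is not zero. In Theorem \ref{thm:model} we construct the stress tensor of the thermal $P(\phi)_2$ model, compute $G$ from the equation of state, and show that $G\neq0$ outside a discrete set of temperatures.

The use of quadratic trial observables is taken from \cite{LQSY,Prosen,Doyon}. The new step is to control their time evolution by two-point functions alone. If a sound mode changes slowly, then so does its square, and this implication needs only static moment bounds and the KMS condition. On the other hand, the correlation of the square with the time derivative of the mode is a static quantity, proportional to $G$. The two facts are incompatible if the mode lives too long. For the Green--Kubo integral, which refers to wave number zero, we add an induction on scales based on locality.

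\section{Sound waves in a KMS state}\label{sec:setting}

We consider finitely many hermitian fields $\phi_a$ on two-dimensional Minkowski space. Let $\mathfrak A$ be their polynomial $*$-algebra with Schwartz test functions. Translations are denoted by $\alpha_z=\alpha_{t,x}$, and $\alpha_t=\alpha_{t,0}$. We call $A\in\mathfrak A$ \emph{entire} if $t\mapsto\alpha_tA$ extends to an entire function in the topology of the test functions. We fix an even real $\eta\in\mathcal D(\RR)$ of integral one and put
\[
 \chi(t,x)=\pi^{-1/2}\ee^{-t^2}\eta(x).
\]
Then $\phi_a(\chi)$ is entire. The connected (truncated) functions of a state $\omega$ are denoted by $\omega^c$.

\begin{definition}\label{def:state}
A translation invariant state $\omega$ on $\mathfrak A$ with tempered $n$-point functions is a \emph{clustering KMS state} at inverse temperature $0<\beta<\infty$ if the following conditions hold.
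\begin{itemize}
\item[(K)] $\omega(A\,\alpha_{i\beta}B)=\omega(BA)$ for entire $A,B$.
\item[(L)] In the GNS representation the fields commute at spacelike distances.
\item[(C)] For every $n$, the functions
$\omega^c\big(\alpha_{w_1,x_1}\phi_{a_1}(\chi)\otimes\dots\otimes\alpha_{w_n,x_n}\phi_{a_n}(\chi)\big)$
decrease faster than any inverse power of $\max|x_i-x_j|$, uniformly for $w_1,\dots,w_n$ in compact subsets of $\CC$.
\end{itemize}
\end{definition}

Condition (C) concerns bounded times only. It is a non-perturbative counterpart of the decay property used in \cite{FL}. We write $\Omega$ for the GNS vector and $L$ for the generator of time translations, so that $(\alpha_wA)\Omega=\ee^{iwL}A\Omega$ for entire $A$.

Suppose that the fields include the components $e=T^{00}$, $g=T^{01}=T^{10}$ and $\sigma=T^{11}$ of a conserved stress tensor,
\begin{equation}\label{eq:cons}
 \partial_te+\partial_xg=0,\qquad \partial_tg+\partial_x\sigma=0 .
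\end{equation}
For every real $c$ the fields $u=g+ce$ and $J=\sigma-c^2e$ then satisfy
\begin{equation}\label{eq:mode}
 (\partial_t+c\,\partial_x)u+\partial_xJ=0 .
\end{equation}
We use the same letters for the fields smeared with $\chi$, and we subtract the expectation values from $u$ and $J$. Put
\[
 \langle A;B\rangle=\int dx\,\omega^c(A\otimes\alpha_{0,x}B),\qquad
 \langle A;B;B'\rangle=\int dx\,dy\,\omega^c(A\otimes\alpha_{0,x}B\otimes\alpha_{0,y}B').
\]
The velocity of sound is given by $c^2=\langle\sigma;e\rangle/\langle e;e\rangle$. With this choice $u$ is the right moving sound mode and $J$ is the viscous stress. The \emph{self-coupling} of the mode is the static quantity
\[
 G=\langle J;u;u\rangle .
\]
Sections \ref{sec:fluct} and \ref{sec:general} use only Definition \ref{def:state} and \eqref{eq:mode}. They apply to any conserved density.

Linear response is described by Kubo's scalar product. For entire $A,B$, and with $A^\circ=A-\omega(A)$, it is
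\[
 (A,B)=\frac1\beta\int_0^\beta ds\,\omega^c(A^*\otimes\alpha_{is}B)
 =\langle A^\circ\Omega,\vartheta(L)B^\circ\Omega\rangle,\qquad
 \vartheta(E)=\frac{1-\ee^{-\beta E}}{\beta E}.
\]
We write $\|A\|=(A,A)^{1/2}$, to be distinguished from the Hilbert space norm $\|A\Omega\|$. Condition (K) gives
\begin{equation}\label{eq:kubo}
 (A^*,B^*)=(B,A),\qquad \beta\,\partial_t(A,\alpha_tB)=i\,\omega([A^*,\alpha_tB]).
\end{equation}
By (C), the function $x\mapsto(A,\alpha_{0,x}B)$ decreases rapidly for all observables used below. By Bochner's theorem,
\[
 (A,B)_k=\int dx\,\ee^{-ikx}(A,\alpha_{0,x}B)
\]
is a positive semidefinite, translation invariant scalar product for every $k$. Its seminorm is denoted by $\|\cdot\|_k$. Spatial translations act trivially with respect to $\|\cdot\|_0$.

\begin{definition}
The \emph{dynamical structure factor} is the positive measure $S_k$ defined by $(u,\alpha_tu)_k=\int\ee^{-i\nu t}S_k(d\nu)$. The \emph{width of the sound peak} and the \emph{Green--Kubo integral} are
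\[
 \Gamma(k)=\int|\nu-ck|\,S_k(d\nu),\qquad
 \zeta(t)=\beta\int_0^tds\,\Big(1-\frac st\Big)(J,\alpha_sJ)_0
 =\frac{\beta}{2t}\Big\|\int_0^tds\,\alpha_sJ\Big\|_0^2 .
\]
\end{definition}

The total mass of $S_k$ is bounded in $k$, so lower bounds on $\Gamma$ persist if $S_k$ is normalized. By \eqref{eq:kubo}, $\Gamma$ is even. If $S^J_k$ is the corresponding measure for $J$, then \eqref{eq:mode} gives
\begin{equation}\label{eq:SJ}
 (\nu-ck)^2S_k(d\nu)=k^2S_k^J(d\nu).
\end{equation}
In particular $\Gamma(k)\le C|k|$. In viscous hydrodynamics $\zeta(t)$ tends to the bulk viscosity, and the sound peak is a Lorentzian with $\Gamma(k)=O(k^2\log|k|^{-1})$. The smearing with $\chi$ only suppresses large frequencies and wave numbers.

\section{Fluctuation observables}\label{sec:fluct}

For $f\in\mathcal S(\RR)$ and $R\ge1$ we put
\[
 A_R(f)=R^{-1/2}\int dx\,f(x/R)\,\alpha_{0,x}A .
\]
Increments along the sound ray are denoted by $\Delta_tA=\alpha_{t,ct}A-A$. For real $f$ we have
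\begin{equation}\label{eq:basic}
 \frac d{dt}\Big|_{t=0}\alpha_{t,ct}\,u_R(f)=\frac1R\,J_R(f'),\qquad
 \|A_R(f)\|^2=\int\frac{dk}{2\pi}\,R\,|\hat f(Rk)|^2\,\|A\|_k^2 .
\end{equation}

Since $u$ and $J$ have expectation zero, $\big(J,(\alpha_{0,x}u)(\alpha_{0,y}u)\big)$ is the average over $0\le s\le\beta$ of $\omega^c(J\otimes\alpha_{is,x}u\otimes\alpha_{is,y}u)$. The integral of the latter function over $x,y$ does not depend on $s$, because by \eqref{eq:mode} its derivative is the integral of a divergence. Hence this integral equals $G$. Dominated convergence now gives, for real $f,h$ and $R\to\infty$,
\begin{equation}\label{eq:three}
 \big(J_R(f),u_R(h)^2\big)=R^{-1/2}\Big(G\!\int\! fh^2+o(1)\Big),\qquad
 \big(J,u_R(h)^2\big)_0=G\!\int\! h^2+o(1).
\end{equation}

Let $\mathfrak F$ be the unital $*$-algebra of families, indexed by $R\ge1$, which is generated by $(\alpha_wu)_R(f)$ and $(\alpha_wJ)_R(f)$ with $w\in\CC$ and $f\in\mathcal S(\RR)$. Our first observation is that static moment bounds extend to arbitrary times.

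\begin{proposition}\label{prop:moments}
For $A^1,\dots,A^n\in\mathfrak F$, the expectation $\omega(\alpha_{z_1}A^1_R\cdots\alpha_{z_n}A^n_R)$ is bounded uniformly in $R\ge1$ and $z_1,\dots,z_n\in\RR^2$.
\end{proposition}

\begin{proof}
By (C), the connected function of $j\ge2$ generators is $O(R^{1-j/2})$, and it vanishes for $j=1$. This proves the case $n=1$. The case $n=2$ follows from the Cauchy--Schwarz inequality.

For $n\ge3$ we cut the product in the middle and apply the Cauchy--Schwarz inequality again. It remains to bound $\|B_1\cdots B_j\Omega\|$, where $2\le j\le(n+1)/2$ and each $B_i$ is a translate of an element of $\mathfrak F$. By (K),
\[
 \|B_1\cdots B_j\Omega\|^2
 =\omega\big(B_{j-1}^*\cdots B_2^*\,(B_1^*B_1)\,B_2\cdots B_{j-1}\,(B_j\,\alpha_{i\beta}B_j^*)\big).
\]
Each bracket is a single translate of an element of $\mathfrak F$. There are thus $2j-2<n$ factors, and induction on $n$ completes the proof.
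\end{proof}

The next proposition says that the square of a slow mode is slow. It is our only information on four-point functions at large timelike distances.

\begin{proposition}\label{prop:square}
Let $f\in\mathcal S(\RR)$ be real, $X=u_R(f)$ and $0<\varepsilon<1$. Then, uniformly in $R$ and $t$,
\[
 \|\Delta_t(X^2)\|\le C_\varepsilon\,\|\Delta_tX\|^{1-\varepsilon}.
\]
\end{proposition}

\begin{proof}
Let $B$ be a fixed finite sum of products as in Proposition \ref{prop:moments}. That proposition bounds $\|\ee^{sL}B\Omega\|$ uniformly, for every real $s$. Both $\vartheta(E)$ and $1/\vartheta(E)$ are bounded by $\ee^{\beta|E|}$. H\"older's inequality for the spectral measure of $L$ in $B^\circ\Omega$ therefore gives
\begin{equation}\label{eq:compare}
 \|B\|\le C_\varepsilon\|B\Omega\|^{1-\varepsilon},\qquad
 \|B^\circ\Omega\|\le C_\varepsilon\|B\|^{1-\varepsilon}.
\end{equation}

Put $X'=\alpha_{t,ct}X$ and $D=X'-X$. Then $\omega(D)=0$ and $\Delta_t(X^2)=X'D+(XD)^*$. By \eqref{eq:kubo},
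\[
 \|\Delta_t(X^2)\|\le\|X'D\|+\|XD\| .
\]
Since $X$ is symmetric, the sequence $n\mapsto\|X^nD\Omega\|$ is logarithmically convex. Together with Proposition \ref{prop:moments} this yields
\[
 \|XD\Omega\|\le\|D\Omega\|^{1-1/n}\,\|X^nD\Omega\|^{1/n}\le C_n\|D\Omega\|^{1-1/n},
\]
and the same holds for $X'$. We apply the first inequality of \eqref{eq:compare} to $XD$ and $X'D$, and the second to $D$. The resulting exponent $(1-\varepsilon)^2(1-1/n)$ can be made arbitrarily close to one.
\end{proof}

Locality enters only through the following statement.

\begin{proposition}\label{prop:cone}
Let $A$ and $B$ be products of one or two observables $u_R(f)$, $J_R(f)$, with fixed functions $f\in\mathcal D(\RR)$. Alternatively let $A=B=J$ and $R=1$. There is a constant $r_0\ge1$ such that, for all $N$,
\[
 |(A,\alpha_{t,x}B)|\le C_N|x|^{-N}\qquad\text{if }|x|\ge2|t|+r_0R .
\]
\end{proposition}

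\begin{proof}
For large $r_0$, the spatial supports of $A$ and $\alpha_{0,x}B$ have distance at least $3|x|/4$. For $t=0$ we expand in connected functions of $u$ and $J$. Every term contains a factor which links the two supports. The assertion follows from (C), since powers of $R$ are bounded by powers of $|x|$.

By \eqref{eq:kubo} it remains to estimate $\omega([A^*,\alpha_{s,x}B])$ for $|s|\le|x|/2$. We cut off the Gaussians in the test functions smoothly, so that their supports lie in $[-|x|/16,|x|/16]$. The resulting observables commute by (L). The error has Schwartz seminorms $O(|x|^{-N})$ for every $N$, and $\omega$ is tempered.
\end{proof}

Let $Y=u_R(f)^2$ with real $f\in\mathcal D(\RR)$. We split the integral which defines $\|\cdot\|_0^2$ at $|x|=CR$, and use the Cauchy--Schwarz inequality inside and Proposition \ref{prop:cone} outside. Doing this for $Y$, for its derivative along the sound ray, and for $\Delta_tY$, we obtain
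\begin{gather}
 \|Y\|_0\le CR^{1/2},\qquad \|\alpha_tY-Y\|_0\le C|t|R^{-1/2},\label{eq:Y1}\\
 \|\alpha_tY-Y\|_0=\|\Delta_tY\|_0\le CR^{1/2}\|\Delta_tY\|+CR^{-1}\qquad(0\le t\le R).\label{eq:Y2}
\end{gather}

\section{Anomalous transport: General discussion}\label{sec:general}

\subsection{The width of the sound peak}

\begin{theorem}\label{thm:sound}
Let $\omega$ be a clustering KMS state, let $u$ and $J$ satisfy \eqref{eq:mode}, and suppose $G\ne0$. For every $\varepsilon>0$ there is a $c_\varepsilon>0$ such that, for all sufficiently small $\kappa>0$,
\[
 \frac1\kappa\int_\kappa^{3\kappa}\Gamma(k)\,dk\ \ge\ c_\varepsilon\,\kappa^{3/2+\varepsilon}.
\]
\end{theorem}

\begin{proof}
Let $R=1/\kappa$ and denote the left hand side by $\gamma$. In the Hilbert space defined by Kubo's scalar product, the translations $\alpha_{t,ct}$ act as a unitary group $\ee^{it\Lambda}$. By the spectral theorem,
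\begin{equation}\label{eq:half}
 \big\||\Lambda|^{1/2}A\big\|^2=\frac1\pi\int_0^\infty\frac{dt}{t^2}\,\|\Delta_tA\|^2 .
\end{equation}

Choose real $f,h\in\mathcal S(\RR)$ with Fourier transforms supported in $1\le|k|\le3$ and with $\int f'h^2\ne0$. For instance, let $\hat h\ge0$ be supported near $\pm5/4$, and let $f'$ be the part of $h^2$ with wave numbers near $\pm5/2$. Put $X=u_R(f)$, $Z=u_R(h)$ and $Y=Z^2$. By \eqref{eq:basic} and \eqref{eq:half},
\[
 \big\||\Lambda|^{1/2}X\big\|^2=\int\frac{dk}{2\pi}\,R\,|\hat f(Rk)|^2\,\Gamma(k)\le C\gamma ,
\]
and the same bound holds for $Z$.

Let $\delta(t)=\|\Delta_tZ\|$ and $\varepsilon<1/4$. For $t\le1/R$ we use $\delta(t)\le Ct/R$, which follows from \eqref{eq:basic}. For $t\ge1/R$ we use $\delta^{2-2\varepsilon}\le R^{4\varepsilon}(\delta^2+R^{-4})$. Proposition \ref{prop:square} and \eqref{eq:half} then give
\[
 \big\||\Lambda|^{1/2}Y\big\|^2\le C\int_0^\infty\frac{dt}{t^2}\,\delta(t)^{2-2\varepsilon}
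 \le CR^{4\varepsilon}(\gamma+R^{-3}).
\]

On the other hand, \eqref{eq:basic} and \eqref{eq:three} show that
\[
 (i\Lambda X,Y)=R^{-3/2}\Big(G\!\int\! f'h^2+o(1)\Big).
\]
Since $|(\Lambda X,Y)|\le\||\Lambda|^{1/2}X\|\,\||\Lambda|^{1/2}Y\|$, we conclude that
\[
 R^{-3}\le CR^{4\varepsilon}\,\gamma\,(\gamma+R^{-3})
\]
for large $R$. This excludes $\gamma\le R^{-3}$ and therefore implies $\gamma\ge C^{-1}R^{-3/2-2\varepsilon}$.
\end{proof}

The theorem also yields the KPZ exponent for the viscosity at nonzero wave number. Suppose that $S^J_k(d\nu)\le C|\nu-ck|^{-a}d\nu$ for all small $k$ and $|\nu-ck|\le1$, where $0<a<1$. Then \eqref{eq:SJ} gives $\Gamma(k)\le C(\lambda+k^2\lambda^{-a})$ for every $0<\lambda\le1$. Hence $\Gamma(k)\le C|k|^{2/(1+a)}$, and Theorem \ref{thm:sound} forces $a\ge1/3$.

\subsection{The Green--Kubo integral}

The Green--Kubo integral refers to $k=0$, whereas the lifetime of a sound wave is governed by the stress at $k\ne0$. Locality connects the two for times up to $1/|k|$. Put
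\[
 \bar J_\tau=\frac1\tau\int_0^\tau ds\,\alpha_{s,cs}J,\qquad v(k,\tau)=\|\bar J_\tau\|_k^2 ,
\]
so that $v(0,\tau)=2\zeta(\tau)/(\beta\tau)$.

\begin{proposition}\label{prop:scales}
Let $0<b<1$ and suppose that $v(0,\tau)\le C\tau^{-b}$ for $\tau\ge1$. Then there is an integer $M\ge2$ such that
\[
 v(k,\tau)\le C'\tau^{-b}\,(1+|k|\tau)\qquad\text{for all }k\in\RR\text{ and }\tau=1,M,M^2,\dots
\]
\end{proposition}

\begin{proof}
The triangle inequality and translation invariance give $v(k,\tau)\le\|J\|_k^2\le C$. They also give $v(k,M\tau)\le v(k,\tau)$ for every positive integer $M$. Let
\[
 V(\tau)=\sup_k\frac{v(k,\tau)}{1+|k|\tau}.
\]

The function $v(\cdot,\tau)$ is the Fourier transform of $F(x)=(\bar J_\tau,\alpha_{0,x}\bar J_\tau)$. By Proposition \ref{prop:cone} there is an $r_1$ such that $|F(x)|\le C_N|x|^{-N}$ for $|x|\ge r_1\tau$ and $\tau\ge1$. Choose $\psi\in\mathcal D(\RR)$ with $\psi(x)=x^2$ on $[-r_1,r_1]$. Replacing $x^2F(x)$ by $\tau^2\psi(x/\tau)F(x)$, we find
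\[
 -\partial_k^2v(k,\tau)=\tau^3\int\frac{dk'}{2\pi}\,\hat\psi\big(\tau(k-k')\big)\,v(k',\tau)+O(1).
\]
Hence $|\partial_k^2v|\le C\tau^2(V(\tau)+\tau^{-1})$ for $|k|\tau\le1$. We apply Taylor's formula to $v(k,\tau)+v(-k,\tau)$ and use $v\ge0$. This gives
\[
 v(k,\tau)\le2v(0,\tau)+C(k\tau)^2\big(V(\tau)+\tau^{-1}\big),\qquad |k|\tau\le1 .
\]
For $|k|\tau\ge1$ we have $v(k,\tau)\le2|k|\tau V(\tau)$ by definition. Dividing both bounds by $1+M|k|\tau$, we obtain
\[
 V(M\tau)\le2v(0,\tau)+\frac{C_1}M\big(V(\tau)+\tau^{-1}\big),
\]
where $C_1$ is independent of $M$ and $\tau$. Choose $M$ with $C_1M^{b-1}\le1/2$. Then $(M\tau)^bV(M\tau)\le C+\frac12\tau^bV(\tau)$, so that $\tau^bV(\tau)$ is bounded along the powers of $M$.
\end{proof}

\begin{theorem}\label{thm:GK}
Under the assumptions of Theorem \ref{thm:sound},
\[
 \limsup_{t\to\infty}\,t^{-a}\zeta(t)=\infty\qquad\text{for every }a<2-\sqrt3 .
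\]
In particular, the Green--Kubo formula does not define a finite viscosity.
\end{theorem}

\begin{proof}
Suppose that $\zeta(t)=O(t^a)$ with $0<a<2-\sqrt3$. Then Proposition \ref{prop:scales} applies with $b=1-a>\sqrt3-1$. Below, $R$, $\tau$ and $t$ are powers of $M$. Fix a real $f\in\mathcal D(\RR)$ with $\int f^2=1$, and put $X=u_R(f)$ and $Y=X^2$. By \eqref{eq:three}, $(J,Y)_0\to G$ as $R\to\infty$. We show that the limit is zero.

We first estimate the increments of $Y$. By \eqref{eq:basic} we have $\Delta_\tau X=(\tau/R)\,(\bar J_\tau)_R(f')$. Proposition \ref{prop:scales} gives $\|\Delta_\tau X\|\le C\tau^{1-b/2}/R$ for $1\le\tau\le R$. We insert this into Proposition \ref{prop:square} and \eqref{eq:Y2}. For $\tau\ge R$ we add up $\tau/R$ increments of length $R$. The result is
\begin{equation}\label{eq:incr}
 \|\alpha_\tau Y-Y\|_0\le C_\varepsilon R^\varepsilon\times
 \begin{cases}
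 \tau^{1-b/2}\,R^{-1/2},&1\le\tau\le R,\\
 \tau\,R^{-(1+b)/2},&\tau\ge R .
 \end{cases}
\end{equation}

Next, time translations form a strongly continuous unitary group on the Hilbert space defined by $(\cdot,\cdot)_0$. Let $\mu_J$ and $\mu_Y$ be the spectral measures of $J$ and $Y$. We have
\[
 \mu_J\{|\nu|\le1/\tau\}\le Cv(0,\tau)\le C\tau^{-b},\qquad
 \mu_Y\{1/(M\tau)<|\nu|\le1/\tau\}\le C\|\alpha_\tau Y-Y\|_0^2 .
\]
Moreover, \eqref{eq:Y1} gives $\mu_Y(\RR)\le CR$ and $\mu_Y\{|\nu|>1\}\le C/R$.

For $t\ge R$ we divide the frequency axis into the set $|\nu|>1$, the shells belonging to $\tau=1,M,\dots,t/M$, and the set $|\nu|\le1/t$. On each piece we apply the Cauchy--Schwarz inequality. By \eqref{eq:incr} the sums over the shells are geometric, and we obtain
\[
 |(J,Y)_0|\le C\Big(R^{-1/2}+R^{\varepsilon+1/2-b}+t^{1-b/2}R^{\varepsilon-(1+b)/2}+t^{-b/2}R^{1/2}\Big).
\]
Let $t$ be comparable to $R^z$. Since $b>1/2$, the right hand side tends to zero for small $\varepsilon$ whenever
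\[
 \frac1b<z<\frac{1+b}{2-b}.
\]
Such a $z$ exists if $b^2+2b-2>0$, that is, if $b>\sqrt3-1$. Hence $G=0$, contrary to the assumption.
\end{proof}

\section{The thermal $P(\phi)_2$ model}\label{sec:model}

Let $m>0$, and let $P$ be a real polynomial of degree at least four which is bounded from below. On the Fock space $L^2(Q)$ of the free field of mass $m$ on the circle $\TT_\ell$ of length $\ell$, we consider
\[
 H_\ell=H_0+\int_{\TT_\ell}dx\,\w{P(\phi(x))} .
\]
Wick powers of $\phi$ always refer to the vacuum covariance on the \emph{line}. The interaction is thus the same for all $\ell$ and $\beta$. Let $\dot\phi=i[H_\ell,\phi]$ be the canonical momentum, and let $T_\pm$ be the normal ordered form of $\frac14(\dot\phi\pm\phi')^2$. We define
\begin{equation}\label{eq:T}
\begin{aligned}
 e&=T_++T_-+\w{\tfrac12m^2\phi^2+P(\phi)},& g&=T_--T_+,\\
 \Theta&=\w{m^2\phi^2+2P(\phi)+\tfrac1{4\pi}P''(\phi)},&\sigma&=e-\Theta .
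\end{aligned}
\end{equation}
Smearing at time zero is denoted by $\Phi[f]=\int dx\,f(x)\Phi(x)$. Then $g[1]$ is the total momentum, and $e[1]$ equals $H_\ell$ up to a constant which vanishes as $\ell\to\infty$. Let $\omega_{\beta,\ell}$ be the Gibbs state of $H_\ell$. Limits $\ell\to\infty$ are taken through the integers. The pressure is
\[
 p(\beta)=\lim_{\ell\to\infty}(\beta\ell)^{-1}\log\Tr\ee^{-\beta H_\ell}.
\]

\begin{theorem}\label{thm:model}
For every $\beta>0$, the Wightman functions of $e,g,\sigma$ in the states $\omega_{\beta,\ell}$ converge to those of a clustering KMS state in which \eqref{eq:cons} holds. The pressure is real analytic. For all $\beta$ outside a discrete subset of $(0,\infty)$, the velocity of sound satisfies $0<c^2<\infty$, and
\begin{equation}\label{eq:G}
 G=-\frac{p'(\beta)}{\beta^2}\,\frac d{d\beta}\Big(\beta^2\big(1-c^2\big)\Big)\ \ne\ 0 .
\end{equation}
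At these temperatures the conclusions of Theorems \ref{thm:sound} and \ref{thm:GK} hold.
\end{theorem}

The proof occupies the rest of this section. We use the following standard facts \cite{SH,Simon,GlJ,HK,GRS}.
\begin{itemize}
\item[(P1)] Smeared Wick powers lie in $L^q(Q)$ for all $q<\infty$. Add to $H_0$ an integrated Wick polynomial of even degree, with smooth coefficients and strictly positive leading coefficient. The sum is essentially self-adjoint and bounded from below. For a fixed leading coefficient the bound is at most polynomial in the other coefficients. The operator $\ee^{-tH_\ell}$ is of trace class, and it maps $L^2$ into $L^4$ for large $t$. The lowest eigenvalue of $H_\ell$ is simple.

\item[(P2)] Let $\mathfrak M(I)$ be the von Neumann algebra of the time zero Weyl operators localized in an open interval $I$. The dynamics of $H_\ell$ maps $\mathfrak M(I)$ at time $t$ into $\mathfrak M(I+[-|t|,|t|])$.

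\item[(P3)] The imaginary time correlations of $\phi$ and its Wick powers in $\omega_{\beta,\ell}$ are expectations $\EE_\ell$ in the $P(\phi)_2$ measure on the torus $\TT_\beta\times\TT_\ell$. The transfer operator in the $x$-direction is generated by $\hat H=H_\beta-\inf\spec H_\beta$ (Nelson symmetry). More precisely, a function $F$ of the field in a strip $\TT_\beta\times[j,j+1]$ defines an operator $\hat F$ with $\|\hat F\|\le C\|F\|_{L^{q_0}}$. Here $q_0<\infty$, and the norm refers to the free measure on $\TT_\beta\times\RR$. For functions in consecutive distinct strips, separated by gaps $d_j\ge0$,
\[
 \EE_\ell(F_1\cdots F_n)=\Tr\big(\hat F_1\ee^{-d_1\hat H}\cdots\hat F_n\ee^{-d_n\hat H}\big)\big/\Tr\ee^{-\ell\hat H}.
\]
Moreover $p(\beta)=p_0(\beta)-\beta^{-1}\inf\spec H_\beta$, where $p_0$ is the pressure of the free field.
\end{itemize}
As $\ell\to\infty$, the expectations in (P3) converge to those in the ground state of $H_\beta$. The limit is the Euclidean measure of the thermal model of \cite{HK,GeJ}.

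\subsection{The case of finite volume}

\begin{proposition}\label{prop:finite}
After smearing in space and time, the fields \eqref{eq:T} map $C^\infty(H_\ell)$ into itself. They satisfy \eqref{eq:cons} and commute at spacelike distances.
\end{proposition}

\begin{proof}
Let $\mu_k=(k^2+m^2)^{1/2}$. The part of $T_\pm[f]$ which conserves the particle number has a kernel bounded by $C|\hat f(k-k')|(\mu_k\mu_{k'})^{1/2}$. The pair creation kernel is a multiple of
\[
 \hat f(k+k')\,(\mu_k\mp k)(\mu_{k'}\mp k')\,(\mu_k\mu_{k'})^{-1/2}.
\]
Since $(\mu_k+k)(\mu_k-k)=m^2$, we have $(\mu_k\mp k)(\mu_{k'}\mp k')\le C(1+|k+k'|)^2$. This kernel is therefore square summable. It follows that $T_\pm[f]$ is $H_0$-bounded, as an operator and as a form. The bounds are uniform if $\phi$ and $\dot\phi$ are convolved with an even mollifier of compact support, and the mollified operators converge strongly on $D(H_0)$.

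By (P1), $H_0$ and all smeared Wick polynomials of degree at most $\deg P$ are form bounded by $H_\ell$. Hence so are the densities \eqref{eq:T}. After smearing in time, a commutator with $H_\ell$ acts as a derivative on the test function. This proves the first assertion.

Let $\mathcal D_0=D(H_0)\cap L^4(Q)$, with the norm $\|H_0\psi\|_2+\|\psi\|_4$. All densities, and $H_\ell$, map $\mathcal D_0$ continuously into $L^2(Q)$. Polynomials in finitely many modes are dense in $\mathcal D_0$, as one sees by approximating in $L^4$ and applying $\ee^{-sH_0}$. The eigenvectors of $H_\ell$ lie in $L^4$ by (P1), and then in $D(H_0)$ by the eigenvalue equation. Their span is dense in $C^\infty(H_\ell)$.

For \eqref{eq:cons} it thus suffices to verify $i[H_\ell,e[f]]=g[f']$ and $i[H_\ell,g[f]]=\sigma[f']$ weakly on polynomials. There Wick's theorem applies, with absolutely convergent sums. Single contractions reproduce the normal ordered classical identities. The double contractions are determined by
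\[
 \big\langle i\,[\,T_\pm[f],\w{\phi(x)^2}\,]\big\rangle_{\rm Fock\ vacuum}=\mp\frac{f'(x)}{4\pi}.
\]
This formula follows from the pair creation kernel and the telescoping sum $\ell^{-1}\sum_{k+k'=q}(k/\mu_k+k'/\mu_{k'})=q/\pi$. The double contractions cancel in the first conservation law. In the second they produce the term $-\w{P''(\phi)}/4\pi$ of $\sigma$.

Finally let $f$ be real and supported in $I$. On $\mathcal D_0$, each density $\Phi[f]$ can be approximated strongly by self-adjoint elements of $\mathfrak M(I)$. For Wick powers one truncates the multiplication operator. For $T_\pm$ one mollifies and then truncates the square. By (P2), the approximants of spacelike separated densities commute. Hence the densities commute weakly between eigenvectors of $H_\ell$. After smearing in time this extends to $C^\infty(H_\ell)$ by continuity.
\end{proof}

\subsection{The case of infinite volume}

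Let each $\Phi_j$ be $T_+$, $T_-$ or a Wick power of degree at most $\deg P$. Let $f_j$ be a real test function supported in an interval of length one. The function
\[
 W_\ell(z_1,\dots,z_n)=\omega_{\beta,\ell}\big(\alpha_{z_1}\Phi_1[f_1]\cdots\alpha_{z_n}\Phi_n[f_n]\big)
\]
of the complex times $z_j$ is defined as a trace. It is holomorphic for $\Im z_1<\dots<\Im z_n<\Im z_1+\beta$, and its boundary value is the Wightman distribution. Let $\gamma$ be the minimum of $1$ and the $n$ gaps in this chain of inequalities. The following estimates are proved in Appendix \ref{app:schwinger}.

\begin{proposition}\label{prop:schwinger}
At purely imaginary times, uniformly for large $\ell$, the following statements hold.
\begin{itemize}
\item[(a)] $|W_\ell|\le(Cn/\gamma)^{Nn}\prod_j\|f_j\|_{C^2}$, with $C$ and $N$ independent of $n$.
\item[(b)] $W_\ell$ converges as $\ell\to\infty$.
\item[(c)] Suppose that the supports of the $f_j$ form two groups which are separated on both sides by a distance $d$. Then $W_\ell$ differs from the product of the functions of the two groups by at most $C_{n,\gamma}\,\ee^{-m_1d}\prod_j\|f_j\|_{C^2}$, where $m_1>0$.
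\end{itemize}
The bounds and the convergence are locally uniform in $\beta$ and in the coefficients of $P$.
\end{proposition}

\begin{proposition}\label{prop:limit}
The Wightman functions of the fields \eqref{eq:T} converge to those of a clustering KMS state. Condition {\rm(C)} holds for $\omega_{\beta,\ell}$ uniformly in $\ell$, with distances measured on the circle.
\end{proposition}

\begin{proof}
We use H\"older's inequality for traces, in the spirit of \cite{JR}. Let $\rho$ be the density matrix, and let $r$ be the smallest even integer with $r\ge\beta/\gamma$. Then
\[
 |W_\ell(z)|\le\prod_j\big\|\rho^{1/2r}\,\Phi_j[f_j]\,\rho^{1/2r}\big\|_r ,
\]
where $\|\cdot\|_r$ is the Schatten norm. The $r$-th power of each factor is a correlation function at $r$ equidistant imaginary times. Hence (a) gives
\[
 |W_\ell(z)|\le C_n\gamma^{-2Nn}\prod_j\|f_j\|_{C^2}
\]
in the whole tube. By (b) and Vitali's theorem, the $W_\ell$ converge locally uniformly. Because the bound is polynomial in $1/\gamma$, their boundary values converge as tempered distributions in time. A partition of unity in $x$ and the nuclear theorem give tempered distributions in all variables. Positivity, translation invariance, (K), (L) and \eqref{eq:cons} pass to the limit.

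To prove (C), take $f_j=\eta(\cdot-x_j)$ and let $d$ be the largest distance between the $x_j$. The points then form two groups separated on both sides by at least $d/n$. Consider the connected function $W^c_\ell$ in the variables $\xi_j=z_{j+1}-z_j$, on the product of the strips $\beta/2n\le\Im\xi_j\le\beta/n$. There it is bounded by a constant $B$. By (c), and after enlarging $B$, it is bounded by $B\ee^{-m_2d}$ at imaginary points, with $m_2>0$.

In one variable after the other we compare $\log|W^c_\ell/B|$ with a multiple of
\[
 \ee^{-2\pi n|\Re\xi|/\beta}\,\sin(2\pi n\,\Im\xi/\beta-\pi),
\]
which is harmonic on each half strip. On the central lines $\Im\xi_j=3\beta/4n$, the maximum principle gives
\[
 |W^c_\ell|\le B\exp\Big(-m_2d\,\ee^{-2\pi n\sum_j|\Re\xi_j|/\beta}\Big).
\]
In the smeared connected function we shift the time integrations to these lines. Where $\sum_j|\Re\xi_j|\le(\beta/4\pi n)\log d$, the last bound is at most $B\ee^{-m_2\sqrt d}$. The complementary region has Gaussian weight $O(\ee^{-m_3\log^2d})$ with $m_3>0$, uniformly for $w_j$ in compact sets. Both terms decrease faster than any power of $d$.
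\end{proof}

\subsection{The self-coupling of sound}

We rescale lengths by $s>0$ and then restore the mass $m$, both in $H_0$ and in the Wick ordering (see \cite{GRS} for such changes of mass). At coinciding points the covariances of masses $m$ and $sm$ differ by $(\log s)/2\pi$. Therefore
\begin{equation}\label{eq:scaling}
 s^2p(s\beta;P)=p(\beta;P_s)+c_0(s),\qquad
 P_s=\tfrac12(s^2-1)m^2\phi^2+s^2\exp\Big(\frac{\log s}{4\pi}\,\partial_\phi^2\Big)P .
\end{equation}
Here $c_0(s)$ is a difference of free vacuum energy densities. It is analytic, and independent of $\beta$ and $P$. The lowest eigenvalue of $H_\beta$ is simple and isolated, and changes of the coefficients of $P$ are form bounded perturbations. By (P3), $p$ is therefore analytic in these coefficients. By \eqref{eq:scaling} it is jointly analytic in $\beta$ and the coefficients.

The following statement on high temperatures is proved in Appendix \ref{app:hot}.

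\begin{proposition}\label{prop:hot}
As $\beta\to0$, we have $\beta^2p(\beta)\to\pi/6$ and $\beta^{-1}\big(\pi/6-\beta^2p(\beta)\big)\to+\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:model}]
It remains to prove the statements on $c$ and $G$. We first express integrated correlations through the pressure.

Let $B,B'\in\{e,g\}$. On the circle, the spatial integrals of $B$ and $B'$ are conserved. By the uniform version of (C),
\[
 \langle A;B;B'\rangle=\lim_{\ell\to\infty}\ell^{-1}\,\omega_{\beta,\ell}^c\big(A[1]\otimes B[1]\otimes B'[1]\big),
\]
and similarly for $\langle A;B\rangle$. We also consider the Hamiltonians $H_\ell+\lambda\Theta[1]$ for small $\lambda$, which belong to the same class of models. The convergence is locally uniform in $\beta$ and $\lambda$, so it may be interchanged with derivatives. In particular, an insertion of $e$ acts as $-\partial_\beta$. Writing a prime for $\partial_\beta$, we get
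\[
 \mathcal E:=\omega(e)=-(\beta p)',\qquad \omega(\Theta)=-\partial_\lambda p,\qquad \langle e;e\rangle=-\mathcal E' .
\]

The derivative of $P_s$ at $s=1$ is the polynomial which defines $\Theta$. Hence \eqref{eq:scaling} gives $2p+\beta p'=-\omega(\Theta)+\mathrm{const}$, that is, $\omega(\sigma)=p+\mathrm{const}$.

By stationarity and \eqref{eq:cons}, the difference $\omega^c(\sigma\otimes\alpha_{0,x}e)-\omega^c(g\otimes\alpha_{0,x}g)$ does not depend on $x$. By (C) it vanishes. Thus
\begin{equation}\label{eq:gg}
 \langle g;g\rangle=\langle\sigma;e\rangle=-p' .
\end{equation}
The identity $\langle g;g\rangle=-p'$ holds for every $\lambda$, and $g[1]$ commutes with the Hamiltonian. Differentiating it with respect to $\beta$ and $\lambda$, we find
\[
 \langle e;g;g\rangle=p'',\qquad
 \langle\Theta;g;g\rangle=\beta^{-1}\partial_\lambda p'=-\beta^{-1}(\mathcal E'-p').
\]

The analytic functions $-p'$ and $-\mathcal E'$ are limits of variances, hence nonnegative. By Proposition \ref{prop:hot}, neither vanishes identically. So $c^2=p'/\mathcal E'$ is positive and finite outside a discrete set. Reflection symmetry gives $\langle J;g;e\rangle=\langle J;e;g\rangle=0$. Since $J=(1-c^2)e-\Theta$ up to a constant,
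\[
 G=\langle J;g;g\rangle+c^2\langle J;e;e\rangle
 =(1-c^2)p''+\frac{\mathcal E'-p'}\beta+c^2\big(p''-c^2\mathcal E''\big).
\]
We insert $\beta p''=-2p'-\mathcal E'$ and $\mathcal E'=p'/c^2$. This yields $G=-2(1-c^2)p'/\beta+p'\,(c^2)'$, which is the formula in \eqref{eq:G}.

Suppose that the zeros of $G$ accumulate in $(0,\infty)$. By analyticity, $\beta^2(1-c^2)$ is then a constant $A$. This is a first order differential equation for $p'$, with the solution
\[
 p'(\beta)=\mathrm{const}\cdot\beta^{-2}\,|\beta^2-A|^{-1/2}
\]
for small $\beta$. If $A\neq0$, then $p=O(1/\beta)$ as $\beta\to0$. If $A=0$, then $p=a_0+a_1\beta^{-2}$. Both possibilities contradict Proposition \ref{prop:hot}.
\end{proof}

\section{Conclusion}

We have shown that the KMS condition, locality and spatial clustering already force anomalous transport in one space dimension, as soon as sound has a static self-coupling. For the $P(\phi)_2$ model this gives an unconditional result at every coupling and at all temperatures outside a discrete set. The general theorems also cover theories in higher dimensions on a tube with periodic transverse directions, if the transversally integrated fields satisfy their hypotheses.

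Some condition like $G\ne0$ is necessary. In a conformal theory $J=0$, and sound is not damped at all. By \eqref{eq:G}, $G$ vanishes identically exactly for the equations of state $c^2=1-A/\beta^2$. These belong to conformal theories and their $T\bar T$ deformations, for which finite diffusion has been predicted \cite{MPY}.

Our results are lower bounds. The exponent of Theorem \ref{thm:sound} is the conjectured one. The exponent $2-\sqrt3\approx0.268$ of Theorem \ref{thm:GK} falls short of the conjectured $1/3$, and the growth is obtained only along a sequence of times. The loss occurs in \eqref{eq:incr}, where increments over times longer than the wavelength are added without cancellations. Matching upper bounds cannot follow from our general hypotheses, since these allow for free massive fields, where transport is ballistic. We make no claim about the logarithmic divergence expected in two space dimensions, or about the viscosity in three.

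\appendix
\section{Imaginary time correlations of the stress tensor}\label{app:schwinger}

\begin{proof}[Proof of Proposition \ref{prop:schwinger}]
We first remove all insertions by Gaussian integration by parts \cite{GlJ}. Let $\mathcal C=(-\Delta+m^2)^{-1}$ on the torus. In the sense of power series in the $\psi_j$,
\[
 \EE_\ell\prod_j\w{\ee^{\phi(\psi_j)}}_{\mathcal C}
 =\exp\Big(\sum_{i<j}\langle\psi_i,\mathcal C\psi_j\rangle\Big)\,
 \EE_\ell\exp\Big(-\sum_{r\ge1}\frac1{r!}\int\Big(\sum_j\mathcal C\psi_j\Big)^r\,\w{P^{(r)}(\phi)}\Big).
\]
This expresses $W_\ell(i\tau_1,\dots,i\tau_n)$ as a finite sum over graphs. The insertion $\Phi_j$ is a vertex at $y_j=(\tau_j,x_j)$, integrated against $f_j(x_j)$, with one leg for each factor of the field. The legs of $T_\pm$ carry the derivative $\partial_\pm=\frac12(\partial_x\mp i\partial_\tau)$. There are three possibilities for a leg.
\begin{enumerate}
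\item It is joined to a leg of another vertex. This gives a derivative of $\mathcal C(y_i-y_j)$ of order at most two.
\item It is joined to a leg of the same vertex. This gives a reordering constant, which is bounded and converges as $\ell\to\infty$.
\item It belongs to a group $B$ of at most $\deg P$ legs. The group contributes, under the expectation $\EE_\ell$, the random variable
\[
 F_B=-\int dy\,k_B(y)\,\w{P^{(|B|)}(\phi(y))}.
\]
Here $k_B(y)$ is the product of the propagators $\mathcal C(y_j-y)$ or $\partial_\pm\mathcal C(y_j-y)$ of these legs.
\end{enumerate}
For $T_\pm$ we first derive this representation with spatially mollified fields. Since $\dot\phi=i[H_\ell,\phi]$, the insertion is then obtained by differentiating two insertions of $\phi$ with respect to their times and letting these times coincide. On the operator side the mollifier can be removed by the uniform form bounds in Proposition \ref{prop:finite}. On the side of the graphs it can be removed by the following estimates.

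\emph{The kernels.} Away from the origin, $\mathcal C$ and its derivatives decay exponentially in $x$, uniformly in $\ell$, and they converge as $\ell\to\infty$. At the origin $\mathcal C$ has a logarithmic singularity, and
\[
 \partial_\pm\mathcal C(\tau,x)=-\frac1{4\pi(x\pm i\tau)}+O(1).
\]
Thus $\partial_\pm\mathcal C$ and all powers of $\mathcal C$ are locally in $L^{3/2}$, and their mollified versions converge there. The only other singular factor is $(\partial_\pm\mathcal C)^2$, which occurs if both legs of a vertex $T_\pm$ lie in the same group. In this case $x_j$ appears nowhere else in the graph, and we integrate over it first. For $\tau\ne0$,
\[
 \int\frac{f(x)\,dx}{(x-x'\pm i\tau)(x-x''\pm i\tau)}=\frac{\tilde f(x')-\tilde f(x'')}{x'-x''},\qquad
 \tilde f(x')=\int\frac{f(x)\,dx}{x-x'\pm i\tau}.
\]
The derivative of $\tilde f$ is bounded by $C\|f\|_{C^2}$, uniformly in $\tau$. Averaging $x'$ and $x''$ with the mollifier, we see that the most singular term is uniformly bounded and converges for $\tau\neq0$. The other terms converge in $L^{3/2}$.

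Factors of $k_B$ which come from different vertices are singular on different lines $\tau=\tau_j$, and these have distance at least $\gamma$. Hence the $L^{3/2}$ norm of $k_B$ on a unit strip is at most $C\gamma^{-N}$, times the norms of those $f_j$ which have been integrated. It carries in addition an exponentially decaying factor in the distance from the strip to each vertex involved.

\emph{The expectations.} Decompose $F_B$ into its contributions from the unit strips. By Young's inequality and hypercontractivity, the $L^q$ norm of such a contribution in the free measure is at most $Cq^N$ times the $L^{3/2}$ norm of its kernel. By (P3), the same holds for the interacting measure, uniformly in $\ell$. With $N$ suitably enlarged, there are at most $Nn$ legs and at most $(Nn)^{Nn}$ graphs. H\"older's inequality now gives (a).

The operator $\hat H$ has a simple ground state, a spectral gap and a trace class semigroup. By (P3), expectations of products of strip variables therefore converge as $\ell\to\infty$. Dominated convergence gives (b).

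In the situation of (c), a graph is exponentially small in $d$ if a propagator or a group $B$ links the two sets of vertices. In the other graphs we restrict each $k_B$ to the strips within distance $d/3$ of its vertices, again with an exponentially small error. The two sets of strip variables are then separated on both sides by transfer operators of length at least $d/3-2$. Replacing these by the projection onto the ground state factorizes the expectation, up to an exponentially small error. This proves (c).

The gap of $\hat H$ and all other constants are locally uniform in $\beta$ and $P$. This proves the last assertion.
\end{proof}

\section{The pressure at high temperature}\label{app:hot}

\begin{proof}[Proof of Proposition \ref{prop:hot}]
On the circle of length one, let $K=H_0-\frac12m^2\int\w{\phi^2}+\mathrm{const}$ be the massless Hamiltonian. We choose the constant such that the infimum of this quadratic form is zero. Diagonalizing mode by mode, one finds
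\begin{equation}\label{eq:zero}
 \inf\spec\Big(K+\tfrac12s^2\!\int\!\w{\phi^2}\Big)=\frac s2+O(s^2),\qquad s\downarrow0,
\end{equation}
where the linear term is due to the constant mode. For the free field,
\[
 \beta^2p_0(\beta)=-\beta\int\frac{dk}{2\pi}\,\log\big(1-\ee^{-\beta\mu_k}\big)=\frac\pi6-\frac{m\beta}2+o(\beta).
\]
We use \eqref{eq:scaling} with inverse temperature $1$ and $s=\beta$, once for $P$ and once for the free field, and subtract. With (P3) and \eqref{eq:zero} this gives
\[
 \frac\pi6-\beta^2p(\beta)=\inf\spec\Big(K+\beta^2\!\int\!\w{U_\beta(\phi)}\Big)+o(\beta),\qquad
 U_\beta=\tfrac12m^2\phi^2+\exp\Big(\frac{\log\beta}{4\pi}\,\partial_\phi^2\Big)P .
\]
The polynomial $U_\beta$ has the same leading term as $P$. Its other coefficients are polynomials in $\log\beta$.

Since $\beta^2U_\beta\to0$, fixed trial vectors show that the upper limit of the right hand side is at most $\inf K=0$. For a lower bound we fix $M>0$ and write the operator as
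\[
 \Big((1-\beta^2)K+\tfrac12\beta^2M^2\!\int\!\w{\phi^2}\Big)
 +\beta^2\Big(K+\int\!\w{U_\beta(\phi)-\tfrac12M^2\phi^2}\Big).
\]
By \eqref{eq:zero}, the first term is bounded from below by $\beta M/2-O(\beta^2)$. Since $\deg P\ge4$, (P1) bounds the second from below by $-C_M\beta^2|\log\beta|^N$. Hence
\[
 \liminf_{\beta\to0}\,\beta^{-1}\big(\pi/6-\beta^2p(\beta)\big)\ge M/2 .
\]
As $M$ was arbitrary, both assertions follow.
\end{proof}

\end{document}
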